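\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\Gh}{\widehat G}
\newcommand{\Th}{\widehat T}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ree}{{}^2F_4}

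\title{Large Ree Groups, Groups of Type $F_4$\\ and the Inverse Galois Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that infinitely many large Ree groups $\Ree(2^k)$ are Galois groups over the rational numbers. We also realise $F_4(\ell^k)$ for infinitely many $k$ when $\ell\neq3,13$ is fixed, and for a positive density set of primes $\ell$ when $k$ is fixed. The groups are residual images of Galois representations attached to automorphic forms on the compact form of $F_4$, which we find in the cohomology of a Shimura variety of type $E_6$. The Ree groups come from a parity argument: a square root of Frobenius permutes certain mod~$2$ Hecke eigensystems, and their number is odd.
\end{abstract}

\section{Introduction}

Automorphic forms are the main source of Galois groups over $\Q$ that are of Lie type, of fixed rank, and defined over a finite field of large degree. For $\mathrm{PSL}_2(\F_{\ell^k})$, Wiese \cite{Wi} fixes $\ell$ and obtains infinitely many $k$, while Dieulefait and Wiese \cite{DW} fix $k$ and obtain a positive density set of $\ell$. In \cite{DW} these are called the \emph{vertical} and the \emph{horizontal} direction. Khare, Larsen and Savin \cite{KLS} carried the vertical result over to the types $B_n$, $C_n$ and $G_2$. A horizontal result for symplectic groups is proved in \cite{ADSW}.

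These works use Galois representations coming from classical groups, and they do not reach type $F_4$. The groups $F_4(\ell)$ over prime fields, $\ell>3$, are realised by rigidity \cite{GLY}, and Patrikis \cite{Pa} constructed individual $\ell$-adic representations with monodromy $F_4$. The large Ree groups $\Ree(2^k)$, $k$ odd, pose a further problem. They are defined by an isogeny that exists only in characteristic~$2$, so no monodromy group in characteristic zero singles them out. We know of no realisation over $\Q$ of any of them with $k\ge3$. Our main result is the following.

\begin{thm}\label{main}
\begin{enumerate}[(a)]
\item For infinitely many odd $k$, the simple group $\Ree(2^k)$ is a Galois group over $\Q$. Each of these fields is unramified outside a fixed finite set and one further prime.
\item For every prime $\ell\neq3,13$, the group $F_4(\ell^k)$ is a Galois group over $\Q$ for infinitely many $k$.
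\item For every $n\ge1$, the group $F_4(\ell^n)$ is a Galois group over $\Q$ for all $\ell$ in a set of primes of positive density.
\end{enumerate}
\end{thm}

Here is the idea for (a). In characteristic $2$, the group $F_4$ has an isogeny $\tau$ whose square is Frobenius. The fixed group of $\tau^k$ is a Ree group exactly when $k$ is odd. We show that $\tau$ acts on mod~$2$ automorphic eigensystems and preserves the parity of their multiplicities (Theorem~\ref{tau}). We also exhibit a virtual space of automorphic forms of dimension $169$. Some orbit therefore has odd length. The local condition defining this space imitates the good-dihedral primes of Khare and Wintenberger, as used in \cite{DW}.

The Galois representations come from a Shimura variety of type $E_6$. We prove the Eichler--Shimura relation that we need from the integral models of Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}. More general results on these models are announced in \cite{MY}; we do not use them. No local-global compatibility is assumed. The two pieces of it that we need come from a congruence modulo $13$ and from the ordinary locus.

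The fixed point method of Sections 2 and 3 is that of Treumann and Venkatesh \cite{TV}, who observed that it brings out exceptional isogenies. The treatment of the ordinary locus follows Faltings--Chai, B\"ultel and Wedhorn (see \cite{We}), and Lemma~\ref{dim} is modelled on Xiao--Zhu \cite{XZ}. Passing from a congruence relation to a Galois representation is in the spirit of Nekov\'a\v r \cite{Ne}. The use of a Steinberg place follows Kottwitz \cite{Ko2} and Kret--Shin \cite{KrS}.

\subsection*{Notation}

Let $\zeta$ be a primitive $12$th root of unity, $F=\Q(\sqrt3)$ and $E=\Q(\zeta)$. The extension $E/F$ is unramified at all finite places. We write $\Gal_E$ for the absolute Galois group and $\Frob_w$ for a geometric Frobenius element. The letter $\lambda$ denotes an embedding of $\Qb\subset\mathbb C$ into some $\Qb_\ell$. A finite set of primes $S\supset\{2,3,13,37,61\}$ is fixed in Theorem~\ref{model}; it depends on no other choice.

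Let $\Gh$ be the split group $F_4$, with maximal torus $\Th$ and set of short roots $\Psi$. For $c\in\Th$ put
$$P(c,X)=(X-1)^3\prod_{\beta\in\Psi}(X-\beta(c)).$$
This is the characteristic polynomial of $c$ on either $27$-dimensional representation of $E_6$. We extend it to a class function on $\Gh$. The set $\Psi$ is a root system of type $D_4$, which gives the following facts.
\begin{enumerate}[(R1)]
\item Any $16$ elements of $\Psi$ include a pair $\pm\beta$ and generate $X^*(\Th)$.
\item A real linear form takes a given nonzero value on at most $11$ elements of $\Psi$.
\item A subsystem with $12$ roots has type $A_3$. Modulo its span, the other roots form two classes.
\end{enumerate}
A Coxeter element $w$ of $F_4$ has characteristic polynomial $X^4-X^2+1$. If $t\ne1$ in the maximal torus has order prime to $6$ and $w(t)$ is a power of $t$, then $t$ is strongly regular. Indeed, a nonempty $w$-stable set of roots spans a sublattice whose index involves only $2$ and $3$.

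\section{Automorphic forms on $F_4$}

Let $J$ be the Albert algebra of hermitian $3\times3$ matrices over the integral definite octonions, and let $G=\mathrm{Aut}(J)$. This is a reductive group of type $F_4$ over $\Z$ with $G(\mathbb R)$ compact \cite{Gr}. We regard it as a group over $F$. Fix distinct primes $p,q,r\notin S$ such that
\begin{equation}\label{primes}
q\equiv r\equiv1 \bmod 12,\qquad q\equiv r\equiv2\bmod 13^2,\qquad q\text{ has order }12\text{ modulo }p.
\end{equation}
Let $A\subset G(\F_q)$ be a Coxeter torus. It is the cyclic group $\Z[\zeta]/(q-\zeta)$ of order $q^4-q^2+1$. All prime factors of this number are $1$ modulo $12$, and $13$ divides it exactly once. Let $\theta$ and $\omega$ be characters of $A$ of orders $p$ and $13$, and put
$$e_\theta=\frac1{|A|}\sum_{t\in A}\theta(t)^{-1}\bigl(1-\omega(t)^{-1}\bigr)\,[t].$$
This is a difference of two idempotents, and it is supported on strongly regular elements.

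Let $K=\prod_{v\nmid r}K_v$, where $K_v=G(\cO_v)$ for $v\nmid q$ and $K_v$ is the kernel of reduction for $v\mid q$. Let $\mathcal B$ be the product of the barycentrically subdivided buildings at the two places above $r$. The group $G(F)$ acts freely on
$$\Omega=G(\A_{F,f}^r)/K\times\{\text{cells of }\mathcal B\},$$
because $K_v$ is torsion free for $v\mid q$. The quotient is a finite cell complex $X$. The group $A\times A$ acts on it through the two places above $q$.

A dominant weight $\xi=(\xi_1,\xi_2)$ of $G(F\otimes\mathbb R)$ gives a local system $V_\xi$ on $X$. We call an automorphic representation of $G$ a \emph{Steinberg form} if it is the Steinberg representation at both places above $r$. By Casselman's theorem \cite[XI]{BW} and strong approximation, $H^*(X,V_\xi)$ consists of the Steinberg forms of weight $\xi$ and level $K$, in degree $8$, and of the constants, in degree $0$, if $\xi=0$.

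Let $\Sigma$ be the set of places of $F$ above the primes that are $1$ modulo $12$ and not in $S\cup\{q,r\}$. The \emph{system} of a Steinberg form is its family $c=(c_v)_{v\in\Sigma}$ of Satake parameters. When we reduce modulo $\lambda$, or allow level at $\ell$, we omit the places above $\ell$. For $f$ in the spherical Hecke algebra at $\Sigma$, the Lefschetz number of $f\cdot(e_\theta\otimes e_\theta)$ on $X$ has the form
$$L_\theta(f)=\sum_c n_\theta(c)f(c),\qquad n_\theta(c)\in\Z.$$
Here $c$ runs over the systems of Steinberg forms of weight $0$ and level $K$, since $e_\theta$ kills the constants. For a system $\m$ modulo $\lambda$, let $n_\theta(\m)$ be the sum of the $n_\theta(c)$ over the $c$ reducing to $\m$.

\begin{prop}\label{count}
We have $L_\theta(1)=169$.
\end{prop}

\begin{proof}
Only elements $\gamma\in G(F)$ of finite order whose reductions above $q$ are conjugate into $A\setminus\{1\}$ contribute to the trace formula. Such a $\gamma$ is regular, and its order $n$ divides $|A|$. Hence $\Gal(F(\mu_n)/F)=(\Z/n)^\times$ embeds in the Weyl group, which forces $n=13$. These elements form one stable class. Galois acts on the character group of their centraliser $T$ through the four characters $\chi$ of order $12$ modulo $13$.

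For $k=\Q$ or $F$, let $m_k$ be the contribution of this stable class to the dimension of the forms of level one and weight $0$ over $k$. The dual torus of $T$ has no nontrivial Galois invariants, so only stable orbital integrals occur. They equal $1$ away from $13$ \cite[\S\S7, 9]{Ko1}. As $13$ splits in $F$, the volume formula for tori \cite{GG} gives
$$m_\Q=a\prod_\chi\tfrac12L(0,\chi),\qquad m_F=a^2\prod_\chi\tfrac12L(0,\chi)\cdot\tfrac12L(0,\chi\varepsilon),$$
where $a$ is the local integral at $13$ and $\varepsilon$ is the character of $F$. If $\chi(2)=\zeta$, the formula for the first Bernoulli number gives
$$-\tfrac12L(0,\chi)=\tfrac1{13}(\zeta^3-6\zeta^2-4\zeta-2),\qquad -\tfrac12L(0,\chi\varepsilon)=\chi(2)+\chi(3)+\chi(4)+\chi(5).$$
These numbers have norms $1/13$ and $13$. The genus of $G$ over $\Z$ has two classes, with groups $2^2.O_8^+(2).S_3$ and ${}^3D_4(2).3$ \cite{Gr}. The first has order prime to $13$. The second has one class of elements of order $13$, with centraliser of order $13$. So $m_\Q=1/13$, whence $a=1$ and $m_F=1$.

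Above $q$ and $r$ the torus $T$ is an unramified Coxeter torus, and its first cohomology vanishes. Above $r$, the Euler--Poincar\'e function therefore has the same orbital integral as the unit function \cite{Ko2}. At each place above $q$, the element $e_\theta$ multiplies the orbital integral by $\sum_{t^{13}=1}(1-\omega(t)^{-1})=13$. Thus $L_\theta(1)=13^2m_F$.
\end{proof}

Modulo $13$, this count is carried by systems that come from a torus.

\begin{prop}\label{thirteen}
Let $\m$ be a system modulo $\lambda\mid13$ with $n_\theta(\m)\neq0$, and let $L=E(\mu_{13})$. There is a homomorphism $\eta:\Gal_L\to\Th(\Fb_{13})$ such that $\eta(\Frob_w)$ is conjugate to $\m_v$ for almost all primes $w\mid v$ of degree one. The image of every inertia group above $q$ has order divisible by $p$.
\end{prop}

\begin{proof}
Let $M^i$ be the summand of the integral $\lambda$-adic cochains of $X$ belonging to $\m$ and to the character $\theta\otimes\theta$ of the prime-to-$13$ part of $A\times A$. By hypothesis, some $t=(t_1,t_2)$, with both $t_j$ of order $13$, has nonzero trace on some $M^i$. This module is then not free over the group ring of $\langle t\rangle$, so its reduction has nonzero Tate cohomology. The Tate cohomology of a permutation module is the space of functions on the fixed points, and a commuting operator acts on it by restriction of its kernel. Hence $(\m,\theta\otimes\theta)$ occurs in the functions on the cells of $X^t$.

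The set $X^t$ is a union of sets $T(F)\backslash\{x\in\Omega:\gamma x=xt\}$, where $\gamma\in G(F)$ has order $13$ and centraliser $T$. The group $T(\A_{F,f})$ acts on such a set from the left. Suppose $v\in\Sigma$ splits in $L$. Then the fixed set of $\gamma$ in $G(F_v)/K_v$ is $T(F_v)/T(\cO_v)$. The restriction of a spherical function to $T(F_v)$ is congruent modulo $13$ to its Satake transform. Indeed, the norm of $v$ is $1$ modulo $13$, and $\gamma$ acts freely on the nontrivial cosets in the sum defining the constant term.

So there is an $\Fb_{13}$-valued character $\psi$ of $T(F)\backslash T(\A_{F,f})$ with $\psi_v$ corresponding to $\m_v$ for all these $v$. Above $q$ the fixed set is a single free $A$-orbit, so $\psi$ has order divisible by $p$ on $T(\cO_v)$. Compose $\psi$ with the norm from $L$, which is surjective on units above $q$, and apply class field theory.
\end{proof}

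\section{Twisted endoscopy and the special isogeny}

The isometry group of the determinant of $J$ is simply connected of type $E_6$. It has the involution $\sigma(g)=(g^*)^{-1}$, where $g^*$ is the adjoint for the trace form, and the fixed group is $G$. Let $H$ be its adjoint group, twisted by $\sigma$ along $E/F$. Then $H$ is reductive over $\cO_F$, compact at infinity, and $H^\sigma=G$.

The group $F_4$ is related to $(H,\sigma)$ in two ways. Let $Y$ be the cocharacter lattice of $H$. The fixed group has cocharacter lattice $Y^\sigma$. The principal endoscopic group, whose dual is $\widehat H^\sigma=\Gh$, has cocharacter lattice $Y_\sigma$. The natural map
$$N:Y^\sigma\to Y_\sigma$$
sends short coroots to long coroots, and long coroots to twice short coroots. Identify both lattices with $X^*(\Th)$. Then $N^2=2$, and in characteristic $2$ the endomorphism of $\Th$ defined by $N$ is the restriction of the special isogeny $\tau$.

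We use the transfer of \cite{KS} from $H\sigma$ to the principal endoscopic group, and from there to its inner form $G$. For this endoscopic datum the transfer factor is $1$. Thus a transfer is a function with the same stable orbital integrals on corresponding strongly regular classes.

\begin{lem}\label{local}
Up to nonzero constants, which in (ii) and (iv) depend only on $v$, we have the following transfers.
\begin{enumerate}[(i)]
\item At infinity, the twisted character of highest weight $\xi$ transfers to the character of $V_\xi$.
\item At every finite $v$, the unit spherical function transfers to the unit. At a split $v$, a spherical function $f\sigma$ transfers to $bf$, where $b$ restricts Satake transforms to $\Th$.
\item Above $r$, the Lefschetz function of the building transfers to the Euler--Poincar\'e function.
\item Above $q$, for $1\ne t\in A$, the function $1_{tK^H_v\sigma}$ transfers to $1_{t^uK_v}$. Here $K_v^H$ is the kernel of reduction and $u=q^4-q$.
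\item At a split $v$, for regular dominant $\eta\in Y^\sigma$, the function $1_{I\eta(\varpi)I\sigma}$ transfers to $1_{I(N\eta)(\varpi)I}$. Here $I$ denotes the Iwahori subgroup of either group.
\item At every finite $v$, the characteristic function of any sufficiently small compact open subgroup of $G(F_v)$ is a transfer.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the twisted Weyl character formula. Part (ii) is the twisted fundamental lemma, known in every residue characteristic \cite{Ng,Wa,LMW,LW}.

In (iii), the orbital integral of either function at an element with centraliser $T$ is $1/\mathrm{vol}\,T(F_v)$ if $T$ is anisotropic, and $0$ otherwise \cite{Ko2,BLS}. The nonzero stable integrals are therefore $|H^1(F_v,T)|/\mathrm{vol}\,T(F_v)$. Corresponding centralisers are related by an isogeny of degree $4$, which preserves this quantity by the local Euler characteristic formula. Every elliptic class is a norm, because $H^2$ of an anisotropic torus vanishes.

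In (iv) and (v), each element of the support is strongly regular and conjugate into a single torus $T$ with $H^1(F_v,T)=0$. The orbital integrals are constant on the support. In (iv) they equal $|A|\,\mathrm{vol}(K_v)/\mathrm{vol}\,T(\cO_v)$, and likewise for $H$. Part (v) concerns the elementary functions of \cite{La1}. It remains to identify the norm on $A$. After composition with a Weyl element, $N$ commutes with a Coxeter element and doubles the invariant form. It is then multiplication by $1+\zeta^3$ times a root of unity. Changing the Weyl element, we may take it to be $(1+\zeta^3)\zeta^4=\zeta^4-\zeta$.

For (vi), Harish-Chandra descent identifies stable orbital integrals near $\sigma$ with those near $0$ in $\mathrm{Lie}\,H^\sigma$. The nonstandard transfer of \cite{Wa,Ng}, which applies in both directions, identifies these with the stable orbital integrals near $0$ in the Lie algebra of the endoscopic group.
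\end{proof}

\begin{prop}\label{compare}
There is a constant $C\neq0$ with the following property. Let $f=\otimes f_v$ on $H(\A_F)\sigma$ have transfer $f^G$. Suppose that these are as in (iii) above $r$, and have strongly regular support at some place. Then the trace of $f$ on the automorphic forms on $H$ is $C$ times the trace of $f^G$ on those on $G$.
\end{prop}

\begin{proof}
Both groups are anisotropic, and only strongly regular classes contribute. Apply the stabilisation \cite[Theorem 6.4.C]{KS} to each side. A contributing centraliser $T$ is anisotropic at $v\mid r$. Hence a nontrivial global endoscopic character restricts to a nontrivial character of $H^1(F_v,T)$. The orbital integrals at $v$ are constant on stable classes, so all such terms vanish. The two remaining terms are constant multiples of the same sum of stable orbital integrals.
\end{proof}

\begin{cor}\label{lift}
Let $\pi$ be a Steinberg form of weight $\xi$, unramified outside $qr\ell$. Let $v_0\nmid\ell$ be a place above $37$ or $61$. There is an automorphic representation of $H$ of weight $\xi$ with the same system as $\pi$. It is Steinberg above $r$, has Iwahori fixed vectors at $v_0$, and is unramified wherever else $\pi$ is.
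\end{cor}

\begin{proof}
Use (i) at infinity, (iii) above $r$, (vi) at the other ramified places, (v) at $v_0$ and (ii) elsewhere. Both spectral sums are finite. On $G$, the terms with the same image in $\widehat H$ as the system of $\pi$ give a positive combination of Jacquet exponents at $v_0$, evaluated at $N\eta$. This is nonzero for some $\eta$.

By linear independence of Hecke characters, a representation of $H$ with this system has nonzero twisted trace. Above $r$ it is unitary with nonzero continuous cohomology, hence trivial or Steinberg. If it were trivial at one such place, it would be a $\sigma$-stable character, hence trivial. Then $\pi$ would be trivial too.
\end{proof}

Define $\Omega_H$ and $X_H=H(F)\backslash\Omega_H$ in the same way as $\Omega$ and $X$.

\begin{lem}\label{fixed}
We have $\Omega_H^\sigma=\Omega$ and $X_H^\sigma=X$.
\end{lem}

\begin{proof}
The fixed set of $\sigma$ in the building above $r$ is the building of $G$ \cite{PY}. We claim that $(H(F_v)/H(\cO_v))^\sigma=G(F_v)/G(\cO_v)$ for all finite $v$, including $v\mid 2$. By unramified descent we may assume that $H$ is split. Since $\sigma$ acts by $-1$ on $\pi_1(H)=\Z/3$, a fixed coset is represented by some $g^{-1}$ in the simply connected group, with $gg^*$ integral.

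Now $gg^*$ is the quadratic operator $U_x$ of $x=g(1)$. In the Albert algebra over the residue field, $U_y=0$ implies $y=0$. So $x$ is integral, of determinant $1$. The isometries carrying $1$ to $x$ form a $G$-torsor over $\cO_v$, which is trivial by Lang's theorem (see \cite{GPR} for these facts on Albert algebras). The claim follows. It also holds at level $K_v^H$ above $q$, since this is a pro-$q$ group. Thus $\Omega_H^\sigma=\Omega$.

A fixed cell of $X_H$ lifts to a cell fixed by some $\sigma'\in H(F)\sigma$. Freeness gives $\sigma'^2=1$. The level at $q$ shows that $\sigma'$ is geometrically conjugate to $\sigma$. Its rational class is given by an element of $H^1(F,G)$, whose associated form $H^{\sigma'}$ is compact at infinity. This element is trivial by the Hasse principle. So every fixed cell has a $\sigma$-fixed lift, and by freeness the lift is unique modulo $G(F)$.
\end{proof}

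\begin{thm}\label{tau}
Define $\theta'$ by $\theta'(t^u)=\theta(t)$. For every system $\m$ modulo $\lambda\mid2$ we have
$$n_\theta(\tau\m)\equiv n_{\theta'}(\m)\pmod 2.$$
\end{thm}

\begin{proof}
Let $f$ be a $\sigma$-invariant, $\lambda$-integral spherical function on $H$ at $\Sigma$. Let $k(x,y)$ be the kernel of $f\cdot(e_\theta\otimes e_\theta)$ on the cells of $X_H$. It is $\lambda$-integral and $\sigma$-invariant. The twisted Lefschetz number is
$$L^H(f)=\sum_x(-1)^{\dim x}k(x,\sigma x).$$
The terms with $x\ne\sigma x$ are equal in pairs. For fixed $x$, the value $k(x,x)$ is a sum over $H(F)$, in which the terms outside $G(F)$ are again equal in pairs. By Lemma~\ref{fixed}, $L^H(f)\equiv L_\theta(f|_G)$ modulo $\lambda$.

As $u\equiv1\bmod13$, Lemma~\ref{local} and Proposition~\ref{compare} give $L^H(f)=C'L_{\theta'}(bf)$, with $C'$ independent of $f$. Taking $f=1$ and using Proposition~\ref{count}, we find $C'\equiv1$. Therefore
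$$L_\theta(f|_G)\equiv L_{\theta'}(bf)\pmod\lambda.$$

Let $\sum_{y\in Y}a_y[y]$ be the Satake transform of $f$ at one place. Pairing terms in the constant term shows that $f|_G$ has transform $\sum_{y\in Y^\sigma}a_y[y]$ modulo $\lambda$. Pairing $y$ with $\sigma y$ shows that $bf$ has transform $\sum_{y\in Y^\sigma}a_y[Ny]$. Thus $(bf)(\m)=(f|_G)(\tau\m)$. Taking sums over Weyl orbits, we see that every spherical function on $G$ modulo $\lambda$ is some $f|_G$. The theorem follows by linear independence of characters.
\end{proof}

\section{A Shimura variety of type $E_6$}

Let $H'$ be the inner form of $H$ that is $E_{6(-14)}$ at the first real place and is isomorphic to $H$ at all other places. It exists because the centre of $\widehat H$ has no nontrivial Galois invariants. It defines projective Shimura varieties $\Sh_U$ of dimension $d=16$ over $E$. We always take the level $U$ inside the principal congruence subgroup of level $13$, which is neat.

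In this section $v$ denotes a rational prime. We write $\cG$ for the model of $\mathrm{Res}_{F/\Q}H'$ over $\Z_v$, and $\mu$ for the minuscule cocharacter.

\begin{thm}[Bakker--Shankar--Tsimerman, Madapusi--Youcis]\label{model}
There is a finite set $S$ such that the following holds for $v\notin S$ and $U_v=\cG(\Z_v)$. At each prime above $v$, the variety $\Sh_U$ has a smooth projective model $\cS$ with ample canonical bundle. Its prime-to-$v$ congruence covers are finite \'etale. Moreover:
\begin{enumerate}[(i)]
\item The canonical $\cG(\Z_v)$-local system $\mathbf E$ is crystalline. It is associated with an $F$-crystal $\mathbf D$ with $\cG$-structure of type $\mu$.
\item The maps from the completion of $\cS$ to the stacks of truncated $(\cG,\mu)$-apertures are smooth, and the map to the untruncated stack is formally \'etale.
\item The $\mu$-ordinary locus is open and dense, and each of its closed points has a canonical lift, which is a special point.
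\end{enumerate}
\end{thm}

\begin{proof}
See \cite{BST} and the theorems in the introduction of \cite{MY}, applied at level $13$. The statement on covers is the property called limpidity there. It makes $S$ independent of $U$.
\end{proof}

Assume from now on that $v\notin S$ and $v\equiv1\bmod12$, so that $\cG$ is split. Put $k=\Fb_v$. Over perfect rings, apertures are the same as $F$-crystals with $\cG$-structure of type $\mu$ \cite{GM}. Locally they are given by $b=h\mu(v)$, with $h$ in the Witt vector loop group $L^+\cG$. So (ii) says that, after perfection and a smooth cover, the truncation of $h$ defines a smooth map from $\cS_k$ to $L^n\cG$. It also shows that the canonical bundle is determined by the Hodge filtration of $\mathbf D$.

Let $\mathrm{Gr}$ be the Witt vector affine Grassmannian \cite{Zh}, with base point $o$, Frobenius $\varsigma$ and relative position $\inv$. Put $X(b)=\{g\in\mathrm{Gr}:\inv(g,b\varsigma g)=\mu\}$. For ordinary $b$ it has dimension $0$ \cite[\S3]{Zh}.

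\begin{lem}\label{dim}
If $b$ is not ordinary, its Newton stratum in $\cS_k$ has codimension greater than $\dim X(b)$.
\end{lem}

\begin{proof}
For dominant $\eta,\nu$ and large $n$, consider
$$\Xi=\{(h,g)\in L^n\cG\times\mathrm{Gr}:\ \inv(o,g)=\eta,\ \ \inv(g,h\mu(v)\varsigma g)=\mu,\ \ \inv(o,\mu(v)\varsigma g)=\nu\}.$$
Since $\mu$ is minuscule, the triples in $\mathrm{Gr}$ with successive positions $\eta,\mu$ and total position $\nu$ form at most one orbit under the loop group. If they exist, then $\nu=\eta+w\mu$ for a Weyl element $w$. The same holds for successive positions $\mu,\eta$.

Hence the possible $\varsigma g$ form one orbit under the connected stabiliser of $o$ and $\mu(v)^{-1}o$. For given $g$, the possible $h$ form one double coset under the connected stabilisers of $g$ and $\mu(v)\varsigma g$ in $L^n\cG$. So $\Xi$ is a fibre bundle with irreducible base and fibre. If it is nonempty, it contains the point $(1,(w^{-1}\eta)(v))$, at which $h\mu(v)$ is ordinary.

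The ordinary part of $\Xi$ is thus open and dense, and it is quasi-finite over $L^n\cG$. The rest has dimension less than $\dim L^n\cG$. Letting $\eta$ and $\nu$ vary gives the claim for the Newton strata of $L^n\cG$. It passes to $\cS_k$ by smoothness.
\end{proof}

\begin{lem}\label{nondeg}
Let $Z$ be the special fibre of the closure in $\cS\times\cS$ of a Hecke correspondence at $v$. Then $Z$ is finite over the ordinary locus of the first factor, and every component of $Z$ dominates a component of that factor.
\end{lem}

\begin{proof}
As $Z$ has pure dimension $d$, by Lemma~\ref{dim} it suffices to show that $\dim Z_x\le\dim X(b_x)$ for $x\in\cS(k)$. Let $V$ be a component of $Z_x$. Cut by hypersurfaces, extend the base and normalise. This gives a smooth formal scheme whose generic fibre maps to the Hecke correspondence, and whose special fibre $V'$ is quasi-finite and dominant over $V$. Let $y:V'\to\cS_k$ be the second projection.

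The two pullbacks of $\mathbf E[1/v]$ are isomorphic. By functoriality of $D_{\mathrm{cris}}$ \cite{GR}, the $F$-isocrystal $y^*\mathbf D[1/v]$ is isomorphic to the constant one $\mathbf D_x[1/v]$. The lattice $y^*\mathbf D$ thus defines a morphism $V'^{\,\mathrm{perf}}\to X(b_x)$.

Suppose that it contracts a curve, and let $C$ be the smooth complete model of that curve. The map $y$ extends to $C$. So does the isomorphism of $F$-isocrystals, since restriction to a dense open subset is fully faithful \cite[\S5]{Ke}. The resulting map $C^{\mathrm{perf}}\to\mathrm{Gr}$ is constant, so $y^*\mathbf D$ is constant on $C^{\mathrm{perf}}$. The canonical bundle then has degree $0$ on $y(C)$, contrary to ampleness. Hence the morphism is quasi-finite.
\end{proof}

Let $\mathfrak S$ be the formal ordinary locus. The slope filtration of $\mathbf D$ gives a filtration of $\mathbf E$ over its generic fibre. The graded pieces are Tate twists of local systems on $\mathfrak S$. This reduces $\mathbf E$ to a parabolic subgroup $Q=MR$ of type $\mu$, whose unipotent radical $R$ is abelian of dimension $d$. Let $a=\mu(v)^{\pm1}$ be the central element of $M(\Q_v)$ with $a^{-1}R(\Z_v)a=R(v\Z_v)$.

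Call a point $y$ \emph{framed} if it has ordinary reduction $\red(y)$ and comes with a trivialisation of $\mathbf E_y$ compatible with $Q$. The group $Q(\Q_v)$ acts on framed points by Hecke translation.

\begin{lem}\label{frob}
The rule $y\mapsto ya$ defines a lift $\varphi:\mathfrak S\to\mathfrak S$ of the Frobenius morphism $\Fr$. For $n\in R(\Q_v)$ we have $\red(yn)=\red(y)$.
\end{lem}

\begin{proof}
The rule is a section of a Hecke correspondence over the generic fibre of $\mathfrak S$. It extends to $\mathfrak S$ by Lemma~\ref{nondeg} and normality.

Let $y$ be a canonical lift. Inertia acts on $\mathbf E_y$ through a torus, and by powers of the cyclotomic character on the graded pieces. So the cocharacter of the special point $y$ is defined over $\Q_v$ and splits the filtration. By the reciprocity law, a Frobenius element acts on $y$ as translation by $a^{\pm1}$, with a sign independent of $y$. Thus $\varphi$ induces $\Fr$ or $\Fr^{-1}$ on $k$-points, and only the first is a morphism.

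For $n\in R(\Q_v)$ and large $j$, the framed points $yna^j$ and $ya^j$ lie over the same point of $\Sh_U$. Hence $\Fr^j\red(yn)=\Fr^j\red(y)$.
\end{proof}

Let $\sum_i A_iX^i$ be the Hecke polynomial at the chosen prime $w$ of $E$. Its value at a Satake parameter $c$ at the place of $F$ below $w$ is $\det(X-v^8c)$, taken in the $27$-dimensional representation with extremal weight $a$.

\begin{thm}\label{ES}
For $\ell\ne v$, the operator $\sum_iA_i\Frob_w^i$ is nilpotent on the cohomology of $\Sh_U$ with coefficients in any automorphic $\ell$-adic local system.
\end{thm}

\begin{proof}
By Lemma~\ref{frob}, the point $\red(yg)$ for $g\in Q(\Q_v)$ depends only on the image of $g$ in $M(\Q_v)/M(\Z_v)$. So a Hecke operator acts on reductions of framed points through its unnormalised Satake transform to $M$, and $a$ acts as $\Fr$. The transform of the Hecke polynomial has the factor $X-a$. Indeed, $a$ is central in $M$, and it has coefficient $1$ in the transform of its own double coset.

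Thus the cycle $\sum_i\Fr^i\circ A_i$ on $\cS_k\times\cS_k$ has zero fibre over a general point. By Lemma~\ref{nondeg} it is zero. This holds at all prime-to-$v$ levels, so the relation holds on their cohomology with coefficients $\Z/\ell^n$. The Hochschild--Serre spectral sequence gives the theorem.
\end{proof}

The same Frobenius lift gives information at the prime $r$.

\begin{prop}\label{steinberg}
Let $U$ be of Iwahori level above $r$. Let $W\subset H^{d}(\Sh_U,\Qb)$ be a self-dual summand cut out by a Hecke idempotent, on which the Iwahori Hecke algebra acts by the Steinberg character. Assume that $W$ has nonzero Hodge number $h^{d,0}$. Then, for $\lambda\nmid r$, every Frobenius lift at a prime above $r$ has eigenvalues of the form $z,zr,\dots,zr^{16}$ on $W_\lambda$.
\end{prop}

\begin{proof}
Take $v=r$, and define the Iwahori subgroup $I$ by a Borel subgroup of $Q$. Framed points modulo $Q(\Z_r)\cap I$ form the generic fibre of a finite \'etale cover $\mathfrak Y$ of $\mathfrak S$. This is an open subspace of $\Sh_U$ meeting every component. The rule $y\mapsto ya$ again gives a Frobenius lift $\varphi$ on $\mathfrak Y$. Its fibre over $y$ consists of the $r^d$ translates of $y$ by $Ia^{-1}I/I$. So this Hecke operator acts on $d$-forms on $\mathfrak Y$ as the trace $\varphi_*$. On Steinberg vectors it acts by a sign. A nonzero holomorphic form $\alpha$ belonging to $W$ therefore satisfies $\varphi_*\alpha=\pm\alpha$.

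Restrict to an affine open subset of $\mathfrak Y$ where $\alpha\neq0$. The map $\varphi^*$ is divisible by $r$ on $1$-forms, so $\varphi_*$ is divisible by $r$ on $(d-1)$-forms. If $\alpha=d\beta$, then $\alpha=\pm d(\varphi_*^j\beta)$ tends to $0$, which is absurd. So $\alpha$ has a nonzero de Rham class. As $\varphi^*$ is bijective on cohomology and $\varphi_*\varphi^*=r^d$, this class has Frobenius eigenvalue $\pm r^d$.

Apply the semistable comparison theorem \cite{Ts} to a semistable alteration of a model of $\Sh_U$ containing this open subset. The Hyodo--Kato isomorphism is compatible with restriction to the smooth locus. Hence a power of Frobenius on $D_{\mathrm{pst}}$ of the $r$-adic realisation of $W$ has the corresponding power of $r^d$ as an eigenvalue. By duality it also has the eigenvalue $1$. The corresponding vectors are killed by monodromy and lie in $\mathrm{Fil}^0$. So the $r$-adic realisation has a nonzero vector with open stabiliser in the decomposition group.

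By Berkovich \cite{Be}, the cohomology of the topological space underlying the analytification is the smooth part of the $r$-adic cohomology, and is the weight zero part of the $\ell$-adic cohomology. These identifications are functorial. So $W_\lambda$ has a nonzero part of weight zero.

Finally, the $d$th power of monodromy maps the weight $2d$ part of $H^d$ isomorphically onto the weight zero part. For a semistable alteration, this is the map from top homology to top cohomology of the dual complex, which is bijective by positivity over $\Q$. A vector and its first $16$ monodromy images give the required eigenvalues.
\end{proof}

\section{Construction of Galois representations}

Let $\pi$ be as in Corollary~\ref{lift}, with system $c$. Choose a level $U$ at which its lift to $H$ has fixed vectors. We take $U$ of Iwahori level at $v_0$ and above $r$, and hyperspecial at all places outside $S$ where $\pi$ is unramified. Let $W_\lambda(\pi)$ be the part of $H^*(\Sh_U,V_\xi)(8)$ with system $c$ that is Steinberg above $r$.

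It is unramified outside $S\cup\{q,r,\ell\}$. By Theorem~\ref{ES}, for $w\mid v\in\Sigma$ prime to $\ell$,
\begin{equation}\label{roots}
\text{every eigenvalue of $\Frob_w$ on $W_\lambda(\pi)$ is a root of $P(c_v,X)$.}
\end{equation}
Conventions on duals do not matter here, because $c_v$ is conjugate to its inverse. Let $\Gamma_\lambda(\pi)$ be the Zariski closure of the Galois image on the semisimplification. By \eqref{roots}, it has rank at most $4$, and each of its elements has at most $25$ distinct eigenvalues. By \emph{weights} we mean the distinct weights of a maximal torus of $\Gamma_\lambda(\pi)$.

\begin{lem}\label{hodge}
If $\xi$ is regular, there is an $m\ge1$ such that the Hodge--Tate weights of $W_\lambda(\pi)$ are the numbers $\langle\beta,\xi_1+\rho\rangle$ for $\beta\in\Psi$, each taken $m$ times, and $0$, taken $3m$ times. If $\xi=0$, all $17$ steps of the Hodge filtration are nonzero. In particular there are then at least $17$ weights.
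\end{lem}

\begin{proof}
By \cite{DLLZ} and the dual BGG complex, the Hodge--Tate graded pieces are the cohomology groups of $27$ automorphic bundles, indexed by the weights of the minuscule representation. Up to sign, the Euler characteristic of each bundle is computed by a pseudo-coefficient of one discrete series representation \cite{La2}. These $27$ functions have the same stable orbital integrals, namely a fixed multiple of those of the character of the compact form.

Compare $H'$ with $H$ as in Proposition~\ref{compare}, using Euler--Poincar\'e functions above $r$ and regular elementary functions at $v_0$. The latter determine the Jacquet exponents, and hence the dimension of the Iwahori invariants. So, on our part of cohomology, the $27$ Euler characteristics have the same absolute value $m$. It is nonzero by Corollary~\ref{lift}. For regular $\xi$ all cohomology lies in degree $16$ \cite{VZ}. The last assertion follows because the Sen operator lies in the Lie algebra of $\Gamma_\lambda(\pi)$.
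\end{proof}

For the rest of this section, $\pi$ is a Steinberg form of weight $0$ and level $K$, with system $c$. We assume $\ell\notin\{p,q,r\}$ and write $\m$ for the reduction of $c$ modulo $\lambda$.

\begin{prop}\label{generic}
There is a Steinberg form $\pi'$, unramified outside $qr\ell$, whose system $c'$ reduces to $\m$ and which has the following properties.
\begin{enumerate}[(i)]
\item The group $\Gamma=\Gamma_\lambda(\pi')$ has $25$ weights. It equals $\Gamma^\circ Z$, where $Z$ centralises $\Gamma^\circ$, acts by scalars on each weight space, and acts trivially on the zero weight space.
\item For $w\mid v$ in a set of density one, $\Frob_w$ has characteristic polynomial $P(c'_v,X)^m$ on $W_\lambda(\pi')$.
\end{enumerate}
\end{prop}

\begin{proof}
There are finitely many homomorphisms $\Gal_E\to S_{25}$ unramified outside $S\cup\{q,r,\ell\}$. Choose a finite set $\Sigma_0\subset\Sigma$, prime to $\ell$, such that each nontrivial one is nontrivial on a Frobenius element above $\Sigma_0$. We seek $\pi'$ of regular weight $\xi$ such that:
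\begin{itemize}
\item the $24$ numbers $\langle\beta,\xi_1+\rho\rangle$ are distinct;
\item for $v\in\Sigma_0$, no ratio of roots of $P(c'_v,X)$ is a root of unity of order between $2$ and $25$.
\end{itemize}

Add principal level $\ell$ to $X$. Then $V_\xi$ is constant modulo $\lambda$. So the Euler characteristic of the $\m$-part in weight $\xi$ is $\dim V_\xi$ times that in weight $0$. The latter is positive, since only degrees $0$ and $8$ occur. Hence the Steinberg forms of weight $\xi\ne0$ that reduce to $\m$ span a space of dimension at least $\dim V_\xi$.

Let $\xi$ tend to infinity away from the walls. Then $\tr(\gamma\mid V_\xi)/\dim V_\xi\to0$ for $\gamma\neq1$. By the trace formula, the Satake parameters of all forms of a fixed level become equidistributed for the Plancherel measure. Proper subvarieties have measure zero. So the forms violating the second condition span a space of dimension $o(\dim V_\xi)$, and $\pi'$ exists.

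By Lemma~\ref{hodge} there are exactly $25$ weights. The component group permutes them through its action on the based root datum. Suppose that a Frobenius element above $\Sigma_0$ acts nontrivially. Its semisimple part normalises a Borel pair and permutes the weight spaces nontrivially. Two of its eigenvalues then have a ratio that was excluded. So the component group acts trivially, and $\Gamma=\Gamma^\circ Z$, where $Z$ is the centraliser of $\Gamma^\circ$.

Let $z\in Z$, and let $t$ be general in the maximal torus. The element $zt$ has at most $25$ eigenvalues, so the semisimple element $z$ is scalar on each weight space. Thus a general element of each component has exactly $25$ eigenvalues. For Frobenius elements of this kind, which have density one, \eqref{roots} shows that all roots of $P(c_v',X)$ occur. In particular $1$ is an eigenvalue of every $zt$. So one weight is trivial, and $z$ acts trivially on its weight space. That space has dimension $3m$ and the others have dimension $m$. This proves (i) and (ii).
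\end{proof}

Let $R_\m$ be the semisimplified reduction of $W_\lambda(\pi')$. At a prime of $E$ above $q$, choose lifts $t$ and $\Phi$ of the usual generators of the tame quotient, with $\Phi t\Phi^{-1}=t^q$. Let $s$ be the pro-$p$ part of $t$.

\begin{defi}
The system $\m$ is \emph{Coxeter at $q$} if $R_\m(s)\neq1$ at every prime of $E$ above $q$.
\end{defi}

By (ii) and Chebotarev's theorem, this does not depend on $\pi'$. Below we approximate elements of $\Gal_E$ by Frobenius elements. These can be taken in the set of (ii), and outside any given nowhere dense subvariety of $\Gamma_\lambda(\pi)$.

\begin{lem}\label{kernel}
If $g\in\Gal_E$ acts trivially on $W_\lambda(\pi)^{\mathrm{ss}}$, then $R_\m(g)$ is unipotent.
\end{lem}

\begin{proof}
Approximate $g$ by a Frobenius element in $\Gamma_\lambda(\pi)^\circ$ with at least $17$ distinct eigenvalues, all congruent to $1$. By \eqref{roots}, at least $16$ short roots are trivial on $\m_v$. So $\m_v=1$ by (R1).
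\end{proof}

\begin{prop}\label{indep}
If the reduction of $c$ is Coxeter at $q$ for one $\lambda\nmid pqr$, then it is so for all such $\lambda$. In this case $W_\lambda(\pi)$ lies in degree $16$. If moreover $r\equiv1\bmod\ell$, then every Frobenius lift above $r$ has only the eigenvalues $\pm1$ in $R_\m$.
\end{prop}

\begin{proof}
By \eqref{roots} and Lemma~\ref{kernel}, we have $R_\m(s)\ne1$ if and only if $s$ acts nontrivially on $W_\lambda(\pi)$. Assume that this holds. In any representation, the nontrivial eigenvalues of $s$ fall into orbits under $x\mapsto x^q$ whose lengths are multiples of $12$. Approximate $s$ by $\Frob_w$. Then $12$ or $24$ short roots are nontrivial on $\m_v$, and (R3) excludes $12$. So every $\beta(\m_v)$ has order divisible by $p$.

Suppose that $W_\lambda(\pi)$ has a nonzero part in degree $i\ne16$. The eigenvalues of $\Frob_w$ there have a common absolute value different from $1$, so they have the form $\beta(c_v)$. Hence $s$ is nontrivial on this part, and there are at least $12$ such eigenvalues. This contradicts (R2). So only degree $16$ occurs.

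By T.~Saito \cite[Theorem 0.1]{Sa}, the alternating trace of an inertia element composed with an algebraic correspondence is independent of $\lambda\nmid q$. Applied to the powers of $s$ and to the Hecke idempotent defining $W_\lambda(\pi)$, this gives the first claim.

By Lemma~\ref{hodge}, Proposition~\ref{steinberg} now applies. Approximate a Frobenius lift above $r$ by $\Frob_w$. If $r\equiv1\bmod\ell$, at least $16$ short roots take one and the same value on $\m_v$. By (R1) this value is $\pm1$, and $\m_v^2=1$.
\end{proof}

We may therefore say that $c$ itself is Coxeter at $q$.

\begin{cor}\label{sum}
The sum of the $n_\theta(c)$, over the systems $c$ that are Coxeter at $q$, is $169$.
\end{cor}

\begin{proof}
Group the systems by their reductions modulo $\lambda\mid13$. By Proposition~\ref{thirteen}, every reduction $\m$ with $n_\theta(\m)\ne0$ is Coxeter at $q$. So the sum is $L_\theta(1)$.
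\end{proof}

\section{The images of the Galois representations}

\begin{lem}\label{weyl}
Let $\Gamma$ be a connected reductive group of rank at most $4$ in characteristic zero. Suppose that some $s\ne1$ of $p$-power order is conjugate to $s^{q'}$, where $q'\equiv q\bmod p$. Then $\Gamma$ is of type $F_4$, and the conjugation is given by a Coxeter element.
\end{lem}

\begin{proof}
The conjugation is given by a Weyl element that has the eigenvalue $q$ modulo $p$. Its characteristic polynomial must therefore be $X^4-X^2+1$. Among the Weyl groups of rank at most $4$, only that of $F_4$ has a degree divisible by $12$.
\end{proof}

We now restrict the choices in \eqref{primes}. Fix a prime $\ell\neq3,13$, and choose $r$ with $r\equiv1\bmod\ell$. Let $\mathcal M$ be the compositum of $E(\mu_{169})$ and of all Galois extensions of $E$ unramified outside $S\cup\{r,\ell\}$ whose group embeds in $S_3$. It is a finite Galois extension of $\Q$. Choose a large prime $p\equiv1\bmod12$. Finally, choose $q$ such that
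\begin{equation}\label{match}
\text{its Frobenius class in $\Gal(\mathcal M/\Q)$ contains a Frobenius lift at $r$.}
\end{equation}
As $p$ is unramified in $\mathcal M$, we may also prescribe $q$ to be any element of order $12$ modulo $p$.

\begin{thm}\label{image}
Let $c$ be Coxeter at $q$, with reduction $\m$ modulo $\lambda\mid\ell$. There is a homomorphism $\rb:\Gal_E\to\Gh(\Fb_\ell)$, unramified outside $S\cup\{q,r,\ell\}$, such that $P(\rb(\Frob_w),X)=P(\m_v,X)$ for $w\mid v$ in a set of density one. Its image is a simple group $F_4(\ell^k)$ or $\Ree(2^k)$ of order divisible by $p$.
\end{thm}

\begin{proof}
Let $\Gamma=\Gamma^\circ Z$ be as in Proposition~\ref{generic}. Its component group is abelian, so the relation $\Phi s\Phi^{-1}=s^q$ puts $s$ in $\Gamma^\circ$. The two elements are conjugate in $\Gamma^\circ$, which is therefore $\Gh$ by Lemma~\ref{weyl}. A representation of $\Gh$ with $25$ weights is a sum of trivial and $26$-dimensional ones. Each of these has a zero weight, so $Z=1$. After extension of scalars, the compact Galois image lies in a hyperspecial subgroup. Reduction gives $\rb$. The element $\rb(s)$ is strongly regular, and $\rb(\Phi)$ acts on its centraliser $T$ as a Coxeter element $w$.

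We use the theorem of Larsen and Pink \cite[Theorem 0.5]{LP}. A finite subgroup of $\Gh(\Fb_\ell)$ either lies between the fixed group of a Steinberg endomorphism and its derived group, or lies in a proper closed subgroup $M$ with a bounded number of components. For large $p$, the first case is our assertion.

In the second case $\rb(s)\in M^\circ$, since $p$ is large. So $M$ contains a nontrivial $w$-stable subtorus of $T$, and hence $T$ itself. The roots of $M^\circ$ are stable under $w^6=-1$, so $M^\circ$ is reductive. Its long roots form a $w$-stable subsystem of $D_4$. By (R3) this subsystem is empty or everything, and the same holds for the short roots. So the Weyl group of $M^\circ$ lies in one of the two normal subgroups $W(D_4)$ of $W(F_4)$.

The quotient $W(F_4)/W(D_4)$ is $S_3$, and $w$ has order $3$ in it. We obtain a homomorphism
$$\Gal_E\to M/M^\circ\to S_3$$
under which $\Phi$ has order $3$. It is unramified above $q$. Indeed, wild inertia is pro-$q$, and $\rb(t)$ centralises $\rb(s)$, so it lies in $M^\circ$. Thus the homomorphism factors through $\Gal(\mathcal M/E)$. By \eqref{match}, some Frobenius lift above $r$ has image of order $3$. But its image under $\rb$ has order dividing $2\ell^j$ for some $j$, by Proposition~\ref{indep}. This is a contradiction.
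\end{proof}

For the horizontal direction we need the monodromy group in weight $0$.

\begin{prop}\label{monodromy}
Make the above choices with $\ell=2$. Let $\pi$ have weight $0$, level $K$ and a system $c$ that is Coxeter at $q$. Then $\Gamma_\lambda(\pi)=\Gh$ for all $\lambda\nmid pqr$. The resulting homomorphisms $\rho_\lambda:\Gal_E\to\Gh$ satisfy $P(\rho_\lambda(\Frob_w),X)=P(c_v,X)$ for all $w$ prime to $\lambda$ in a fixed set of density one.
\end{prop}

\begin{proof}
First let $\lambda\mid2$ and $\Gamma=\Gamma_\lambda(\pi)$. Let $\Delta\subset\Gal_E$ be the kernel of the action on the weights. Its index is at most $25!$, so it surjects onto the simple group $\rb(\Gal_E)$. Take a minimal closed subgroup of $\Delta$ that surjects onto $\langle\rb(s),\rb(\Phi)\rangle$. It is a Frattini extension of this metacyclic group, so its Sylow pro-$p$ subgroup is normal and procyclic. This gives $s',\Phi'\in\Delta$, with $s'$ pro-$p$, such that $\rb(s')\ne1$ and $\Phi's'\Phi'^{-1}=s'^{q'}$, where $q'\equiv q\bmod p$. By Lemma~\ref{kernel}, $s'$ is nontrivial in $\Gamma$.

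Both $s'$ and $\Phi'$ act on $\Gamma^\circ$ by inner automorphisms. Suppose that $s'$ centralises $\Gamma^\circ$. Then it is conjugated to $s'^{q'}$ by an element preserving every weight space. So it has at least $12$ eigenvalues on one of them. Its product with a general element of the torus then has at least $12+16>25$ eigenvalues, which is impossible. Hence Lemma~\ref{weyl} applies to the adjoint group of $\Gamma^\circ$, and $\Gamma^\circ=\Gh$.

There are now $25$ weights. As in Proposition~\ref{generic} and Theorem~\ref{image}, it follows that $\Gamma$ is connected. The identity of polynomials holds whenever $\Frob_w$ has $25$ distinct eigenvalues.

The $W_\lambda(\pi)$ are cut out of $H^{16}$ by an algebraic correspondence, so they form a compatible system. By Serre's theorems, the number of weights and the component group do not depend on $\lambda$. Proposition~\ref{indep} and Lemma~\ref{weyl} then give $\Gamma_\lambda(\pi)=\Gh$ for the other $\lambda$.
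\end{proof}

\section{Application to the inverse Galois problem}

The group $\Gal(F/\Q)$ acts on systems. It preserves the numbers $n_\theta$ and the property of being Coxeter at $q$, because all our data are symmetric. For invariant systems we can descend to $\Q$.

\begin{lem}\label{descent}
Let $\rb:\Gal_E\to\Gh(\Fb_\ell)$, $\ell\ne3$, have as its image a simple group $D=F_4(\ell^k)$ or $\Ree(2^k)$. Suppose that $P(\rb(\Frob_w),X)=P(\m_v,X)$ on a set of density one, where $\m$ is invariant under $\Gal(F/\Q)$. Then $\rb$ extends to a surjection $\Gal_\Q\to D$.
\end{lem}

\begin{proof}
The irreducible $26$-dimensional representation defined by $\rb$ is isomorphic to its conjugates under $\Gal_\Q$. So the field that it cuts out is Galois over $\Q$, and the conjugation action on $D$ preserves this representation. By Steinberg's tensor product theorem, no nontrivial outer automorphism of $D$ does so. As $D$ has trivial centre, the Galois group of the field is $D\times\Gal(E/\Q)$.
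\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Take $\ell=2$ and fix $r$. The element $u_0=\zeta^4-\zeta$ generates the prime of $E$ above $2$. Hence $E(u_0^{1/4})$ does not contain $E(\sqrt i)$. So there are infinitely many primes $\mathfrak p$ of $E$ of degree one that split in the first field and are inert in the second. The prime $p$ below $\mathfrak p$ is $5$ modulo $8$, so the fourth power $u_0$ has odd order modulo $\mathfrak p$. Take $p$ large, and choose $q\equiv\zeta\bmod\mathfrak p$ satisfying \eqref{match}. Then $u=q^4-q$ has odd order $j$ modulo $p$. By Theorem~\ref{tau},
$$n_\theta(\tau^j\m)\equiv n_\theta(\m)\pmod2.$$

Let $\mathcal A$ be the set of systems modulo $\lambda\mid2$ that are Coxeter at $q$ and have odd $n_\theta$. By Corollary~\ref{sum}, it has odd cardinality. It is stable under $\tau^j$. Indeed, $\m_v$ and $\tau^j\m_v$ have the same order, so by Chebotarev's theorem $R_\m(s)$ is trivial only if $R_{\tau^j\m}(s)$ is.

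The abelian group generated by $\tau^j$ and $\Gal(F/\Q)$ therefore has an orbit of odd length in $\mathcal A$. A system $\m$ in this orbit is invariant under $\Gal(F/\Q)$, and satisfies $\tau^h\m=\m$ for some odd $h$.

Let $\rb$ be given by Theorem~\ref{image}. Suppose that its image is $F_4(2^k)$. Then it contains an element of order $3$ with centraliser of type $C_3T_1$. This semisimple class is determined by its polynomial $P$, being the only class of order $3$ with Brauer trace $8$ in dimension $26$. So it occurs as some $\m_v$. But odd powers of $\tau$ exchange it with the class of type $B_3T_1$, a contradiction.

So the image is $\Ree(2^k)$, and it is a Galois group over $\Q$ by Lemma~\ref{descent}. The field is unramified outside $S\cup\{r,q\}$. The order of the group is divisible by the arbitrarily large prime $p$, so infinitely many $k$ occur.

\smallskip
(b) By Corollary~\ref{sum}, an odd number of systems $c$ are Coxeter at $q$ and have odd $n_\theta(c)$. One of them is invariant under $\Gal(F/\Q)$. For odd $\ell$, apply Theorem~\ref{image} and Lemma~\ref{descent}, and let $p$ grow. For $\ell=2$, take for $p$ a primitive prime divisor of $2^{24j}-1$. Every odd prime dividing $|\Ree(2^k)|$ divides $2^{12k}-1$, with $k$ odd. So the image is not a Ree group.

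\smallskip
(c) Make the choices of Section 6 with $\ell=2$ and $p\equiv1\bmod 24!\,n$. Take an invariant system $c$ as in (b), and let $(\rho_\lambda)$ be given by Proposition~\ref{monodromy}. Let $\mathbb K$ be the number field generated by the coefficients of the polynomials in that proposition. From now on $\ell$ denotes a variable prime.

Apply Larsen's theorem \cite[Theorem 3.17]{L} to the restriction of scalars to $\Q$ of the compatible system $W_\lambda(\pi)^{\mathrm{ss}}$. Its monodromy groups are products of Weil restrictions of $F_4$, which is simply connected and adjoint. The theorem says that the image is hyperspecial for a set of primes $\ell$ of density one. For these $\ell$ and all $\lambda\mid\ell$, the image of $\rho_\lambda$ is thus conjugate to $\Gh(\cO_{\mathbb K,\lambda})$. By Lemma~\ref{descent}, $F_4(\ell^k)$ is a Galois group over $\Q$, where $k$ is the residue degree of $\mathbb K$ at $\lambda$.

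The polynomial $P(\rho_\lambda(s),X)$ has coefficients in $\mathbb K_\lambda$. It has at most $24$ roots different from $1$, and at least one; they have $p$-power order. So the norm of almost every prime of $\mathbb K$ has order at most $24$ modulo $p$. By Chebotarev's theorem, $[\mathbb K(\mu_p):\mathbb K]\le24$. Hence $\mathbb K\cap\Q(\mu_p)$ contains a cyclic field of degree $n$. By \cite[Proposition 7.2]{DW}, a number field with such a subfield has a prime of residue degree $n$ above a positive density set of primes $\ell$. This finishes the proof.
\end{proof}

\begin{rem}
The argument does not say which exponents occur in (a) and (b). Like \cite{DW}, it gives positive density rather than density one in (c), and it does not settle that question for $\mathrm{PSL}_2$ either. The primes $3$ and $13$ are excluded in (b) only because of the last step in the proof of Theorem~\ref{image}.
\end{rem}

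\end{document}
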